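\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

\title{How smooth is the density of states under singular disorder?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Anderson model on $\ZZ$, or on a strip of any width, with a single-site law $\mu$ having moments of all orders. We prove that the integrated density of states and all Lyapunov exponents are $C^\infty$ functions of the energy as soon as $\mu$ gives no mass to sets of Hausdorff dimension zero. This covers every H\"older continuous law, for instance the Cantor measure, at every nonzero coupling. No decay of the Fourier transform of $\mu$ is required, and on a strip only one boundary row needs to have law $\mu$.

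The result follows from a smoothness theorem for the stationary measures of random matrix products. We also show that any prescribed finite order of differentiability persists if the zero-dimensional part of $\mu$ has small enough mass.
\end{abstract}

\maketitle

\section{Introduction}

The Anderson model on the strip of width $W\ge1$ is the random operator on $\ell^2(\ZZ,\mathbb C^W)$ given by
\begin{equation}
\label{model}
(\mathcal H\psi)_n=\psi_{n+1}+\psi_{n-1}+\bigl(\Delta_W+\diag(v_n,w_n)\bigr)\psi_n .
\end{equation}
Here $\Delta_W$ is the adjacency matrix of the path $\{1,\dots,W\}$. The potentials $v_n\in\RR$ of the first row are i.i.d.\ with law $\mu$. The potentials $w_n\in\RR^{W-1}$ of the other rows are i.i.d.\ vectors, independent of $(v_n)$; they may be constant. For $W=1$ there is no $w_n$, and \eqref{model} is the usual model on $\ZZ$. Throughout, $v_n$ and $w_n$ have finite moments of all orders.

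We denote by $N(E)$ the integrated density of states, normalized by $N(+\infty)=1$, and by $\gamma_1(E)\ge\dots\ge\gamma_{2W}(E)$ the Lyapunov exponents of the transfer matrices
\begin{equation}
\label{transfer}
A(E,v,w):=\begin{pmatrix}E-\Delta_W-\diag(v,w)&-I\\ I&0\end{pmatrix}\in\Sp(2W,\RR).
\end{equation}

On $\ZZ$, the function $N$ is locally H\"older continuous for every nondegenerate $\mu$ \cite{LePage,CKM}. An argument of Halperin shows that it need not be Lipschitz when $\mu$ is a Bernoulli law (see \cite{ST}). Simon and Taylor \cite{ST} discovered that very little regularity of $\mu$ changes the picture: $N$ is $C^\infty$ if $\mu$ has a compactly supported density with a fractional derivative in $L^1$. Campanino and Klein \cite{CK} replaced this hypothesis by a power decay of the Fourier transform $\widehat\mu$ and of its derivatives, which allows some singular laws. Klein and Speis \cite{KS} removed the rate of decay. Strips were treated by Klein, Lacroix and Speis \cite{KLS}, and by Glaffig \cite{Glaffig}, who only asks for regularity on the top surface.

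As far as we know, all proofs of infinite differentiability need $\widehat\mu$ to tend to $0$ at infinity. This leaves open the case of a general H\"older continuous law, that is, one with $\mu(J)\le C|J|^\alpha$ for all intervals $J$ and some $\alpha>0$. The middle-third Cantor measure is the simplest example.

We settle this case, under a weaker and purely qualitative hypothesis. Instead of looking for smoothing in a single step, we group the matrices in blocks and use the flattening of convolutions in simple Lie groups \cite{BG,dS,BdS,BIS}. The idea of bringing expansion in groups to this problem is due to Bourgain \cite{Bourgain14}, who obtained finite orders of differentiability for Bernoulli potentials at certain small algebraic couplings.

\subsection{Results}

Let
$$
z(\mu):=\sup\{\mu(Z):\ Z\subset\RR\text{ Borel, of Hausdorff dimension }0\}
$$
be the mass of the zero-dimensional part of $\mu$.

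\begin{theo}
\label{main}
Assume that $z(\mu)=0$. Then, for every $W\ge1$:
\begin{itemize}
\item {\bf Density of states:} $N$ is $C^\infty$ on $\RR$.
\item {\bf Lyapunov exponents:} each $\gamma_j$ is $C^\infty$ on $\RR$.
\end{itemize}
\end{theo}

The hypothesis holds for every H\"older continuous law, and for every law which is absolutely continuous with respect to a countable mixture of such laws. It thus holds for all absolutely continuous laws, for all laws with a power decay of $\widehat\mu$, for the Cantor measure, and for all infinite Bernoulli convolutions, Pisot parameters included. It is preserved by dilations, so there is no condition on the strength of the disorder.

Halperin's example shows that the hypothesis cannot be dropped. However, the conclusion is stable in the following sense.

\begin{theo}
\label{stable}
For all $k$, $W$ and $M$, there exists $\eta>0$ such that $N$ is $C^k$ on $\RR$ whenever $|v_n|,|w_n|\le M$ almost surely and $z(\mu)\le\eta$.
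\end{theo}

Both theorems come from a result on random matrices. Let $G$ be $\SL(d,\RR)$, $d\ge2$, or $\Sp(2W,\RR)$. Let $X$ be the compact manifold of complete flags in $\RR^d$, or of complete isotropic flags in $\RR^{2W}$. We fix a Riemannian metric on $X$ whose volume $dx$ has mass $1$. Let $A(t,v,w)$ be a polynomial map from $\RR\times\RR\times\RR^\ell$ to $G$.

\begin{definition}
\label{spanning}
The map $A$ is \emph{spanning} if there is an integer $r$ such that, for all $t$ and all $w_1,\dots,w_r$, the map
$$
\Phi_r:(v_1,\dots,v_r)\longmapsto A(t,v_r,w_r)\cdots A(t,v_1,w_1)
$$
from $\RR^r$ to $G$ has a surjective differential at some point.
\end{definition}

Let $v$ and $w$ be independent, with moments of all orders, and let $\mu$ be the law of $v$. A measure on $X$ is \emph{stationary} at $t$ if it is the average of its images under $A(t,v,w)$.

\begin{theo}
\label{matrices}
Let $A$ be spanning and let $k\ge0$. There is an integer $q$ such that, for every compact interval $I$ and every $B>0$, the following holds for some $\eta>0$. If $\EE(1+|v|+|w|)^q\le B$ and $z(\mu)\le\eta$, then:
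\begin{itemize}
\item for $t\in I$ there is a unique stationary probability measure, and it has a density $h_t(x)$ which is $C^k$ on $I\times X$;
\item the Lyapunov exponents of the i.i.d.\ products of $A(t,v,w)$ are $C^k$ on $I$.
\end{itemize}
In particular, all these functions are $C^\infty$ if $z(\mu)=0$.
\end{theo}

\begin{remark}
Atomless laws carried by a set of dimension zero are not covered by Theorem~\ref{main}. Some of them fall under \cite{KS}. We come back to the others in Section~\ref{open}.
\end{remark}

Our main external tool is the flattening lemma of Boutonnet, Ioana and Salehi Golsefidy (Theorem~\ref{flattening} below). Flattening was applied to measures of positive dimension by de Saxc\'e \cite{dS2}. The passage from a high-frequency estimate to the regularity of a stationary measure goes back to Bourgain \cite{Bourgain12}, and was developed in \cite{BQ2,Lequen,Kogler} for suitably chosen finitely supported walks.

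\section{Blocks of matrices}
\label{blocks}

We write $\g$ for the Lie algebra of $G$ and $D$ for its dimension. The group $G_0:=\Ad(G)$ is connected, simple, and has trivial centre. We endow it with the distance given by the Hilbert--Schmidt norm on $\mathrm{End}(\g)$. The centre of $G$ acts trivially on $X$, so $G_0$ acts on $X$.

\subsection{The transfer matrices are spanning}

The following statement is close to the Zariski density theorem of Goldsheid and Margulis \cite{GM}. We need a length $r$ which does not depend on the potential of the other rows.

\begin{prop}
\label{strip}
The map \eqref{transfer} is spanning, with $r=2WD$.
\end{prop}

Let $\omega((a,b),(a',b')):=a\cdot b'-b\cdot a'$ be the symplectic form on $\RR^W\times\RR^W$. For $y\in\RR^{2W}$, we define $T_y\in\g$ by $T_yx:=\omega(y,x)y$. The proof of the proposition uses the next lemma, which is established just afterwards.

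\begin{lemma}
\label{generate}
If $y_1,\dots,y_{2W}$ is a basis of $\RR^{2W}$ with $\omega(y_i,y_{i+1})\ne0$ for all $i<2W$, then the $T_{y_i}$ generate the Lie algebra $\g$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{strip}]
Fix $E$ and $(w_n)$. Let $e$ be the first basis vector of $\RR^W$, let $y:=(e,0)$, and set $B_n:=A(E,0,w_n)$. Then $A(E,v,w_n)=(I-vT_y)B_n$.

Fix $n\ge0$. For $1\le i\le2W$, put $C_i:=B_{n+i}\cdots B_{n+1}$ and $y_i:=C_i^{-1}y$. We check the hypotheses of Lemma~\ref{generate}. First,
$$
\omega(y_i,y_{i+1})=\omega(B_{n+i+1}y,y)=-1 .
$$
Next, let $\Psi\in\RR^{2W}$, and let $\psi$ be the formal solution of $\mathcal H\psi=E\psi$, with all $v_j=0$, such that $(\psi_{n+1},\psi_n)=\Psi$. Then $\omega(y_i,\Psi)=\omega(y,C_i\Psi)$ is the first coordinate of $\psi_{n+i}$. Suppose that these $2W$ numbers vanish. The equation, used row after row, shows that the $k$-th coordinate of $\psi_j$ vanishes for $n+k\le j\le n+2W+1-k$. Hence $\psi_{n+W}=\psi_{n+W+1}=0$, and $\Psi=0$. So the $y_i$ form a basis.

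Let $d_n$ be the maximal rank of the differential of $\Phi_n$, with $\Phi_0:=I$ and $d_0:=0$. This sequence is non-decreasing, so it is enough to prove that $d_{n+2W}=d_n$ implies $d_n=D$.

By the constant rank theorem, there is a nonempty open set $U\subset\RR^n$ on which $\Phi_n$ is a submersion onto a submanifold $\Sigma$ of dimension $d_n$. Take $\mathbf v\in U$ and $g=\Phi_n(\mathbf v)$. At the point $(\mathbf v,0)$, the image of the differential of $\Phi_{n+2W}$ contains the translate by $C_{2W}$ of the tangent space of $\Sigma$ at $g$. It also contains the vectors
$$
\frac{\partial\Phi_{n+2W}}{\partial v_{n+i}}=-C_{2W}C_i^{-1}T_yC_i\,g=-C_{2W}T_{y_i}\,g .
$$
If $d_{n+2W}=d_n$, the vector fields $g\mapsto T_{y_i}g$ are therefore tangent to $\Sigma$. So are their iterated brackets, and Lemma~\ref{generate} gives $\dim\Sigma=D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{generate}]
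Set $T_{a,b}x:=\omega(a,x)b+\omega(b,x)a$. These maps depend bilinearly on $(a,b)$ and span $\g$. Moreover $T_{a,a}=2T_a$ and $[T_a,T_b]=\omega(a,b)T_{a,b}$.

Let $\mathfrak s$ be the generated subalgebra, and let $V_j$ be the span of $y_1,\dots,y_j$. Assume that $T_{a,b}\in\mathfrak s$ for all $a,b\in V_j$, which is true for $j=1$. The bracket formula gives $T_{a,y_{j+1}}\in\mathfrak s$ for every $a\in V_j$ with $\omega(a,y_{j+1})\ne0$. These vectors $a$ form a nonempty open subset of $V_j$, hence span it. The assumption thus holds for $j+1$, and we conclude by induction.
\end{proof}

\subsection{Good values of the potential}

From now on, $A$ is any spanning map and $r$ is as in Definition~\ref{spanning}. For $j\ge1$, consider the closed set
$$
F_j:=\bigl\{x\in[-j,j]:\ \mu\bigl((x-\rho,x+\rho)\bigr)\le j\rho^{1/j}\text{ for all }0<\rho\le1\bigr\}.
$$
These sets increase with $j$, and the restriction of $\mu$ to each of them is H\"older continuous.

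\begin{lemma}
\label{exhaust}
We have $\lim_j\mu(F_j)\ge1-z(\mu)$.
\end{lemma}

\begin{proof}
Let $Z$ be the complement of $\bigcup_jF_j$, and let $\alpha>0$. If $x\in Z$ and $j\ge\max(|x|,1/\alpha)$, there is $\rho\le1$ such that $\mu((x-\rho,x+\rho))>j\rho^{1/j}\ge\rho^\alpha$. Necessarily $\rho<j^{-j}$, so such radii are arbitrarily small. By Vitali's covering lemma, $Z$ has finite $\alpha$-dimensional Hausdorff measure. Hence $Z$ has dimension $0$.
\end{proof}

\subsection{Non-concentration of a good block}

For a polynomial $p$, let $\|p\|$ be the largest modulus of its coefficients. We need a standard sublevel estimate.

\begin{lemma}
\label{sublevel}
Let $\mu_0$ be a compactly supported probability measure on $\RR$, H\"older continuous with exponent $\alpha$. For all $n,b\ge1$ there is a constant $C$ such that every nonzero polynomial $p$ on $\RR^n$ of degree at most $b$ satisfies
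$$
\mu_0^{\otimes n}\bigl\{|p|\le\rho\|p\|\bigr\}\le C\rho^{\alpha/(bn)}\qquad(\rho>0).
$$
\end{lemma}

\begin{proof}
We may assume that $\rho$ is small. For $n=1$, write $p(v)=a\prod_i(v-\zeta_i)$, so that $\|p\|\le C|a|\prod_i\max(1,|\zeta_i|)$. If $v\in\supp\mu_0$ is at distance at least $\varepsilon\le1$ from every root, then $|v-\zeta_i|\ge c\,\varepsilon\max(1,|\zeta_i|)$ for all $i$, whence $|p(v)|\ge c'\varepsilon^b\|p\|$. The sublevel set in $\supp\mu_0$ is thus covered by $b$ intervals of length $C\rho^{1/b}$.

For $n>1$, write $p=\sum_ip_i(v_1,\dots,v_{n-1})v_n^i$ and choose $i$ with $\|p_i\|=\|p\|$. By induction, the set where $|p_i|\le\rho^{(n-1)/n}\|p\|$ has measure at most $C\rho^{\alpha/(bn)}$. Outside this set, we apply the case $n=1$ in the variable $v_n$, with $\rho^{1/n}$ in place of $\rho$.
\end{proof}

Let $\cP$ be the space of real functions on $G_0$ spanned by the matrix coefficients of the representations $\Lambda^i\g$, $0<i<D$. It is finite-dimensional and invariant under translations. We fix a norm on it.

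\begin{definition}
Let $\Omega\subset G_0$ be compact, and let $K,\kappa>0$. A probability measure $m$ on $\Omega$ is \emph{$(\Omega,K,\kappa)$-spread} if
$$
m\bigl\{|f|\le\rho\|f\|\bigr\}\le K\rho^\kappa\qquad\text{for all }f\in\cP\setminus\{0\}\text{ and }\rho>0 .
$$
\end{definition}

Let $(v_i,w_i)_{1\le i\le r}$ be independent copies of $(v,w)$. We call the block \emph{good} on the event
$$
\cG_j:=\{v_i\in F_j\text{ and }|w_i|\le j\text{ for }1\le i\le r\}.
$$
Lemma~\ref{exhaust} gives
\begin{equation}
\label{bad}
\lim_{j\to\infty}\PP(\cG_j^c)\le r\,z(\mu).
\end{equation}

\begin{prop}
\label{spread}
Let $I$ be a compact interval, and fix $j$ with $\PP(\cG_j)>0$. Let $m_t$ be the law of $\Ad\Phi_r(v_1,\dots,v_r)$ at the parameter $t$, conditioned on $\cG_j$. There are $\Omega,K,\kappa$ such that $m_t$ is $(\Omega,K,\kappa)$-spread for all $t\in I$.
\end{prop}

\begin{proof}
The supports clearly lie in a fixed compact set. Fix $t\in I$, vectors $w_i$ of norm at most $j$, and $f\in\cP$ of norm $1$. Then $f\circ\Ad\circ\,\Phi_r$ is a polynomial in $v_1,\dots,v_r$ of bounded degree. It is not zero, because $f$ is analytic and the image of $\Phi_r$ has an interior point. Its coefficients depend continuously on $(t,w_1,\dots,w_r,f)$, so its norm is bounded below by compactness. It remains to apply Lemma~\ref{sublevel} to $\mu_0=\mu(\,\cdot\,|F_j)$, and to integrate over the $w_i$.
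\end{proof}

The exponent $\kappa$ may tend to $0$ as $j$ grows. What will matter is that the length $r$ of the block does not depend on $j$.

\section{High frequencies on the flag manifold}
\label{high}

\subsection{Two representations}

Let $J(g,x)$ be the Jacobian of $g\in G_0$ at $x\in X$. We set
$$
\pi(g)\varphi(x):=J(g^{-1},x)^{1/2}\varphi(g^{-1}x),\qquad
\theta(g)\varphi(x):=J(g^{-1},x)\,\varphi(g^{-1}x).
$$
The representation $\pi$ is unitary on $L^2(X)$, whereas $\theta$ describes the action of $G_0$ on densities. We also regard both as representations of $G$. For a measure $m$, we write $\pi(m):=\int\pi(g)\,dm(g)$, and likewise for $\theta$ and for functions on $G_0$.

Let $\Delta\ge0$ be the Laplacian of $X$, and let $\Pi_R$ be the orthogonal projection onto the sum of its eigenspaces with eigenvalue at least $R^2$. In this section, $\|\cdot\|$ is the norm of $L^2(X)$ or the associated operator norm. Our goal is the following estimate.

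\begin{prop}
\label{decay}
Given $\Omega,K,\kappa$, there exist $C,\varepsilon>0$ with the following property. If $m$ is $(\Omega,K,\kappa)$-spread and $m'$ is a complex measure with $|m'|\le m$, then
$$
\|\theta(m')\Pi_R\|\le CR^{-\varepsilon}\qquad(R\ge1).
$$
\end{prop}

Allowing any $m'$ dominated by $m$ will let us pass from $\pi$ to $\theta$, and later from $L^2$ to Sobolev spaces. The proof follows the strategy of Bourgain and Gamburd \cite{BG}, in its non-compact form \cite{BY,BIS}: we first flatten the measure, then use a mixing inequality.

\subsection{Flattening}

Let $P_\delta$ be the indicator function of the ball of radius $\delta$ around the identity of $G_0$, divided by its Haar measure. Let $S^{(\rho)}$ be the $\rho$-neighbourhood of a subset $S$. We quote the $\ell^2$-flattening lemma of \cite[Section~4]{BIS}, which rests on de Saxc\'e's product theorem \cite{dS}. It holds in any connected simple Lie group with trivial centre.

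\begin{theo}[Boutonnet, Ioana, Salehi Golsefidy]
\label{flattening}
Given $a,\kappa>0$, there exist $\beta,\tau>0$ such that the following holds for all small enough $\delta>0$. Let $\sigma$ be a symmetric Borel probability measure on $G_0$, supported in the ball of radius $\delta^{-\beta}$ around the identity. Assume that $\|\sigma*P_\delta\|_2\ge\delta^{-a}$, and that
$$
(\sigma*\sigma)(S^{(\rho)})<\delta^{-\tau}\rho^\kappa
$$
for all $\rho\ge\delta$ and all proper closed connected subgroups $S$. Then $\|\sigma*\sigma*P_\delta\|_2\le\delta^\tau\|\sigma*P_\delta\|_2$.
\end{theo}

We denote by $\check m$ the image of $m$ under $g\mapsto g^{-1}$.

\begin{lemma}
\label{flat}
Given $\Omega,K,\kappa$, there exist $n\ge1$ and $\delta_0>0$ such that, if $m$ is $(\Omega,K,\kappa)$-spread and $\sigma:=\check m*m$, then
$$
\|\sigma^{*n}*P_\delta\|_2\le\delta^{-1/16}\qquad(0<\delta\le\delta_0).
$$
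\end{lemma}

\begin{proof}
We first prove that, for every $l\ge1$ and every proper closed connected subgroup $S$,
\begin{equation}
\label{subgroups}
\sigma^{*l}(S^{(\rho)})\le C_l\,\rho^\kappa ,
\end{equation}
where $C_l$ only depends on $l,\Omega,K,\kappa$. We may assume that $\rho\le1$.

The group $S$ preserves a subspace of $\g$ of dimension $0<i<D$: its Lie algebra, or any line if $S$ is trivial. Represent this subspace by a unit vector $\xi\in\Lambda^i\g$. For every unit vector $\xi'\perp\xi$, the function $f(g):=\langle g\xi,\xi'\rangle$ belongs to $\cP$ and vanishes on $S$. Since $\g$ is simple, the subspace is not preserved by $G_0$, so the maximum of $\|f\|$ over $\xi'$ is positive. This maximum is continuous on the Grassmannian. We can thus choose $\xi'$ with $\|f\|\ge c$, where $c>0$ only depends on $G$.

Write $\sigma^{*l}=\lambda*m$, where the probability measure $\lambda$ lives on a compact set $\Omega'$ determined by $\Omega$ and $l$. The functions $f$ above are uniformly Lipschitz on bounded sets, so $|f|\le C\rho$ on $S^{(\rho)}\cap\Omega'\Omega$. For $b\in\Omega'$, the function $g\mapsto f(bg)$ belongs to $\cP$ and its norm is bounded below. Hence $m\{g:bg\in S^{(\rho)}\}\le C_l\rho^\kappa$, and \eqref{subgroups} follows by integration over $b$.

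Now take $a=1/16$ in Theorem~\ref{flattening}, let $L:=\lceil D/\tau\rceil$, and set $n:=2^L$. The numbers $u_i:=\|\sigma^{*2^i}*P_\delta\|_2$ are non-increasing, and $u_0\le\|P_\delta\|_2\le\delta^{-D}$ for small $\delta$. By \eqref{subgroups}, the measures $\sigma^{*2^i}$, $i<L$, satisfy the conditions on the support and on subgroups once $\delta$ is small in terms of $\Omega,K,\kappa$. If we had $u_L>\delta^{-a}$, the theorem would apply $L$ times and give $u_L\le\delta^{\tau L-D}\le1$, a contradiction.
\end{proof}

\subsection{A mixing inequality}

We fix a basis $Y_1,\dots,Y_D$ of $\g$ such that, for each $i$, there is $Y_i'\in\g$ with $[Y_i',Y_i]=Y_i$. Such a basis exists: a root vector has this property, so do its conjugates, and they span a nonzero ideal of $\g$.

\begin{lemma}
\label{affine}
Let $Y$ be one of the $Y_i$, and let $Q$ be the spectral measure defined by $\pi(e^{bY})=\int_\RR e^{ib\xi}\,dQ(\xi)$. Let $\Omega'\subset G_0$ be compact and let $R\ge3$. If $f\in L^2(G_0)$ is supported in $\Omega'$ and $\varphi$ is in the range of $Q(\{|\xi|\ge R\})$, then
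$$
\|\pi(f)\varphi\|\le C(\Omega')\,R^{-1/2}\|f\|_2\|\varphi\| .
$$
\end{lemma}

\begin{proof}
Let $I_k:=[k,k+1)$. Every complex measure $\lambda$ on $\RR$ satisfies
$$
\int_0^1\Bigl|\int e^{ib\xi}\,d\lambda(\xi)\Bigr|^2db\le C\sum_{k\in\ZZ}|\lambda|(I_k)^2 .
$$
Indeed, it suffices to bound $\mathbf 1_{[0,1]}$ by a nonnegative integrable function whose Fourier transform is supported in $[-1,1]$, and to expand the square.

Let $[Y',Y]=Y$. From $e^{aY'}e^{bY}e^{-aY'}=e^{e^abY}$, we get $\pi(e^{aY'})Q(I_k)\pi(e^{-aY'})=Q(e^{-a}I_k)$. For $\psi\in L^2(X)$, we apply the above inequality to $\lambda=\langle Q(\cdot)\varphi,\pi(e^{-aY'})\psi\rangle$, and obtain
$$
\int_0^1\bigl|\langle\pi(e^{aY'}e^{bY})\varphi,\psi\rangle\bigr|^2db\le C\sum_{|k|\ge R-1}\|Q(I_k)\varphi\|^2\,\|Q(e^{-a}I_k)\psi\|^2 .
$$
For $|k|\ge2$ and any $\xi$, the set of $a$ such that $e^a\xi\in I_k$ has length at most $2/|k|$. Hence $\int_0^1\|Q(e^{-a}I_k)\psi\|^2da\le2\|\psi\|^2/|k|$, and
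\begin{equation}
\label{wavelet}
\int_0^1\!\!\int_0^1\bigl|\langle\pi(e^{aY'}e^{bY})\varphi,\psi\rangle\bigr|^2\,db\,da\le CR^{-1}\|\varphi\|^2\|\psi\|^2 .
\end{equation}

Let $\Omega''$ be the compact set of all $g(e^{aY'}e^{bY})^{-1}$, with $g\in\Omega'$ and $a,b\in[0,1]$. Since the Haar measure is right-invariant, we have for each such $(a,b)$
$$
\int_{\Omega'}|\langle\pi(g)\varphi,\psi\rangle|^2dg\le\int_{\Omega''}\bigl|\langle\pi(e^{aY'}e^{bY})\varphi,\pi(g^{-1})\psi\rangle\bigr|^2dg .
$$
We average over $(a,b)$ and use \eqref{wavelet}. The left-hand side is thus at most $CR^{-1}\|\varphi\|^2\|\psi\|^2$, and the Cauchy--Schwarz inequality ends the proof.
\end{proof}

\begin{lemma}
\label{mixing}
Let $f\in L^2(G_0)$ be supported in a compact set $\Omega'$, and let $R\ge9$. For every unit vector $\varphi$ in the range of $\Pi_R-\Pi_{2R}$,
$$
\|\pi(f)\varphi\|\le C(\Omega')\,R^{-1/4}\|f\|_2 .
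$$
\end{lemma}

\begin{proof}
Each $d\pi(Y_i)$ is the sum of a vector field and of a multiplication by a smooth function. As $G_0$ is transitive on $X$, these vector fields span every tangent space. Using a partition of unity, we can therefore write
$$
\Delta=D_0+\sum_{i=1}^Dd\pi(Y_i)D_i ,
$$
where the $D_i$ are differential operators of order at most $1$.

Put $\varphi_i:=D_i\Delta^{-1}\varphi$. By elliptic regularity, $\|\varphi_i\|\le C/R$ and $\|d\pi(Y_i)\varphi_i\|\le C$. We have $\varphi=\varphi_0+\sum_id\pi(Y_i)\varphi_i$, and we split $d\pi(Y_i)\varphi_i$ according to the spectral measure of $Y_i$. The part where $|\xi|<R^{1/2}$ has norm at most $R^{1/2}\|\varphi_i\|\le CR^{-1/2}$. For these parts and for $\varphi_0$, we use $\|\pi(f)\|\le\|f\|_1\le C\|f\|_2$. The remaining parts have bounded norm, and Lemma~\ref{affine} applies to them with $R^{1/2}$ in place of $R$.
\end{proof}

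\subsection{Decay of high frequencies}

\begin{proof}[Proof of Proposition~\ref{decay}]
We start with $\pi$. Let $\sigma$, $n$, $\delta_0$ be as in Lemma~\ref{flat}. We have $\pi(m')^*\pi(m')=\pi(\sigma')$ for a complex measure $\sigma'$ with $|\sigma'|\le\sigma$. Let $R\ge9$ be such that $\delta:=R^{-2}\le\delta_0$, and let $\varphi$ be a unit vector in the range of $\Pi_R-\Pi_{2R}$. Since $\pi(\sigma')$ is a positive operator, Jensen's inequality gives
$$
\|\pi(m')\varphi\|^{2n}\le\|\pi(\sigma')^n\varphi\|\le\|\pi(\sigma'^{*n}*P_\delta)\varphi\|+\|\varphi-\pi(P_\delta)\varphi\| .
$$
For $Y\in\g$ we have $\|\pi(e^Y)\varphi-\varphi\|\le\|d\pi(Y)\varphi\|\le CR\,|Y|$. So the last term is at most $C\delta R=C/R$ when $R$ is large.

The function $\sigma'^{*n}*P_\delta$ is supported in a fixed compact set, and its modulus is bounded by $\sigma^{*n}*P_\delta$. Its $L^2$ norm is thus at most $R^{1/8}$. By Lemma~\ref{mixing},
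$$
\|\pi(m')\varphi\|^{2n}\le CR^{-1/8}.
$$
Summing over dyadic ranges of frequencies, we get $\|\pi(m')\Pi_R\|\le CR^{-\varepsilon}$ with $\varepsilon:=1/(16n)$. After increasing $C$, this holds for all $R\ge1$.

To deal with $\theta$, we expand in an orthonormal basis $(e_i)$ of eigenfunctions of $\Delta$:
$$
J(g^{-1},x)^{1/2}=\sum_ic_i(g)e_i(x).
$$
As $J$ is smooth and positive, $\sup_\Omega|c_i|$ decays faster than any power of $i$, whereas $\|e_i\|_\infty$ grows at most polynomially. Now $\theta(m')\varphi=\sum_ie_i\,\pi(c_im')\varphi$, and $|c_im'|\le(\sup_\Omega|c_i|)\,m$. The estimate for $\pi$ applies to each term, and the resulting series converges.
\end{proof}

\section{The stationary measure and the Lyapunov exponents}
\label{stationary}

We use the following classical result (\cite{GR,GM}; see \cite[Chapter~10]{BQ}). Let $g$ be a random element of $G$ with $\EE\log\|g\|<\infty$, whose support generates a Zariski dense semigroup. Then there is a unique stationary probability measure $\nu$ on $X$, and
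\begin{equation}
\label{furstenberg}
\gamma_1+\dots+\gamma_i=\int_X\EE\log\|(\Lambda^ig)\,x_i\|\,d\nu(x).
\end{equation}
Here $x_i$ is a unit multivector representing the $i$-dimensional subspace of the flag $x$. In the symplectic case $i\le W$, and $\gamma_{2W+1-i}=-\gamma_i$.

This result applies to $A(t,v,w)$ for every $t$, as soon as $z(\mu)<1$. Indeed, $\supp\mu$ is then infinite. Choose the $w_i$ in the support of the law of $w$. A polynomial which vanishes on $\Phi_r((\supp\mu)^r)$ vanishes on $\Phi_r(\RR^r)$, hence on an open subset of $G$, hence on $G$.

Note also that the positive and negative parts of a stationary signed measure are stationary. Every stationary complex measure is therefore a multiple of $\nu$.

\subsection{A Lasota--Yorke inequality}

Let
$$
\cL_t:=\EE\,\theta\bigl(A(t,v,w)\bigr),
$$
so that $h\,dx$ is stationary if and only if $\cL_th=h$. For a word $\mathbf i=(i_1,\dots,i_l)$, put $\partial_{\mathbf i}:=d\theta(Y_{i_1})\cdots d\theta(Y_{i_l})$. For an integer $s\ge0$, we norm the Sobolev space $H^s=H^s(X)$ by
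$$
|\varphi|_s:=\sum_{|\mathbf i|\le s}\|\partial_{\mathbf i}\varphi\|_{L^2(X)} .
$$
The relation $d\theta(Y)\theta(g)=\theta(g)\,d\theta(\Ad(g^{-1})Y)$ gives
\begin{equation}
\label{commute}
\partial_{\mathbf i}\,\theta(g)=\sum_{|\mathbf i'|=|\mathbf i|}c_{\mathbf i\mathbf i'}(g)\,\theta(g)\,\partial_{\mathbf i'},
\end{equation}
where the $c_{\mathbf i\mathbf i'}$ are polynomials in $\Ad(g^{-1})$. The differential of $g$ on $X$ has norm at most $C\|\Ad g\|$, so the Jacobians are polynomially bounded too. Consequently, there are exponents $p_s$ such that
\begin{equation}
\label{growth}
|\theta(g)\varphi|_s\le C_s\|g\|^{p_s}|\varphi|_s\qquad(g\in G).
\end{equation}
In particular $\cL_t$ is bounded on each $H^s$, locally uniformly in $t$.

\begin{prop}
\label{LY}
For every $s_0\ge1$ there is an integer $q$ such that, for every compact interval $I$ and every $B>0$, the following holds for some $0<\eta<1$. If $\EE(1+|v|+|w|)^q\le B$ and $z(\mu)\le\eta$, there is a constant $C$ such that
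$$
|\cL_t^r\varphi|_s\le\tfrac12|\varphi|_s+C|\varphi|_0\qquad(t\in I,\ 1\le s\le s_0,\ \varphi\in H^s).
$$
\end{prop}

\begin{proof}
With the notation of Proposition~\ref{spread},
$$
\cL_t^r=\PP(\cG_j)\,\theta(m_t)+\EE\bigl[\mathbf 1_{\cG_j^c}\,\theta(\Phi_r)\bigr].
$$
Choose $q$ so that $\|A(t,v,w)\|^{2p_s}\le C(I)(1+|v|+|w|)^q$ for all $s\le s_0$. By \eqref{growth} and the Cauchy--Schwarz inequality, the second term has norm at most $C'\,\PP(\cG_j^c)^{1/2}$ on $H^s$, where $C'\ge1$ only depends on $A$, $s_0$, $I$ and $B$. Take $\eta$ with $C'(r\eta)^{1/2}<1/4$. By \eqref{bad}, we can fix $j$ such that $\PP(\cG_j)>0$ and this norm is at most $1/4$.

We turn to the first term. By \eqref{commute}, $|\theta(m_t)\varphi|_s$ is bounded by a finite sum of terms $|\theta(c_{\mathbf i\mathbf i'}m_t)\,\partial_{\mathbf i'}\varphi|_0$. The functions $c_{\mathbf i\mathbf i'}$ are bounded on $\Omega$. By Propositions~\ref{spread} and~\ref{decay}, each term is at most
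$$
CR^{-\varepsilon}|\varphi|_s+C\,|(1-\Pi_R)\partial_{\mathbf i'}\varphi|_0 ,
$$
uniformly in $t\in I$. The range of $1-\Pi_R$ is a finite-dimensional space of smooth functions, so an integration by parts bounds the last norm by $C_R|\varphi|_0$. Taking $R$ large, we get $|\theta(m_t)\varphi|_s\le\frac14|\varphi|_s+C|\varphi|_0$.
\end{proof}

Until the end of Section~\ref{derivatives}, we fix $s_0$ and $I$, and we work under the hypotheses of Proposition~\ref{LY}. We introduce the operators
$$
M_t\varphi:=\varphi-\cL_t\varphi+\int_X\varphi\,dx .
$$
We also record how $\cL_t$ depends on $t$. We have $\partial_t\theta(A)=\theta(A)\,d\theta(A^{-1}\partial_tA)$, and $A^{-1}\partial_tA$ is polynomial in $(t,v,w)$. Since all moments are finite, \eqref{growth} shows that $t\mapsto\cL_t\varphi$ is $C^i$ with values in $H^s$ for every $\varphi\in H^{s+i}$, and that
\begin{equation}
\label{dt}
|\partial_t^i\cL_t\varphi|_s\le C_{s,i}\,|\varphi|_{s+i}\qquad(t\in I).
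\end{equation}
By Taylor's formula, $t\mapsto\partial_t^i\cL_t$ is then $C^k$ for the operator norm from $H^{s+i+k+1}$ to $H^s$.

\begin{lemma}
\label{invert}
For $1\le s\le s_0$, the operator $M_t$ is invertible on $H^s$, and its inverse is bounded uniformly in $t\in I$.
\end{lemma}

\begin{proof}
For $0\le u\le1$, we have $1-u^r\cL_t^r=\bigl(\sum_{i<r}u^i\cL_t^i\bigr)(1-u\cL_t)$. Proposition~\ref{LY} thus gives
\begin{equation}
\label{apriori}
|\varphi|_s\le C\bigl(|(1-u\cL_t)\varphi|_s+|\varphi|_0\bigr).
\end{equation}
As $H^s$ embeds compactly in $H^0$, each $1-u\cL_t$ has closed range and finite-dimensional kernel on $H^s$. The index of these semi-Fredholm operators does not depend on $u$, so it is $0$. The same is true of $M_t$, a rank-one perturbation of $1-\cL_t$.

Suppose that $M_t\varphi=0$. Since $\cL_t$ preserves integrals, $\int\varphi\,dx=0$. Then $\varphi\,dx$ is a stationary measure of total mass $0$, and $\varphi=0$. So $M_t$ is invertible.

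If the inverses were not uniformly bounded, there would be $t_n\to t$ and $\varphi_n$ with $|\varphi_n|_s=1$ and $|M_{t_n}\varphi_n|_s\to0$. We may assume that $\varphi_n$ converges in $H^0$ to some $\varphi\in H^s$. By \eqref{apriori}, $\varphi\ne0$. By \eqref{dt}, $|(M_{t_n}-M_t)\varphi_n|_0\le C|t_n-t|$. Hence $M_t\varphi=0$, which is impossible.
\end{proof}

\subsection{Derivatives with respect to the parameter}
\label{derivatives}

Differentiating $\cL_t$ costs derivatives on $X$, so the usual perturbation theory on a fixed space is not available. We differentiate along the scale of Sobolev spaces instead, in the manner of Gou\"ezel and Liverani \cite{GL}. Set $l_0:=1$ and $l_k:=2l_{k-1}+k+1$.

\begin{lemma}
\label{loss}
Let $1+l_k\le s\le s_0$. If $t\mapsto f_t$ is $C^k$ from $I$ to $H^s$, then $t\mapsto\varphi_t:=M_t^{-1}f_t$ is $C^k$ from $I$ to $H^{s-l_k}$.
\end{lemma}

\begin{proof}
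For $t,t'\in I$, we have
\begin{equation}
\label{resolvent}
\varphi_t-\varphi_{t'}=M_t^{-1}\bigl[f_t-f_{t'}+(\cL_t-\cL_{t'})\varphi_{t'}\bigr].
\end{equation}
The case $k=0$ follows from Lemma~\ref{invert} and \eqref{dt}.

Let $k\ge1$, and fix $t'$. The bracket in \eqref{resolvent}, divided by $t-t'$, extends to a continuous function of $t$ with values in $H^{s-1}$. By the case $k=0$, the map $t\mapsto\varphi_t$ is differentiable in $H^{s-2}$, and
$$
\partial_t\varphi_t=M_t^{-1}\bigl[\partial_tf_t+(\partial_t\cL_t)\varphi_t\bigr].
$$
By induction, $\varphi_t$ is $C^{k-1}$ in $H^{s-l_{k-1}}$. The new bracket is therefore $C^{k-1}$ in $H^{s-l_{k-1}-k-1}$. A second use of the induction hypothesis shows that $\partial_t\varphi_t$ is $C^{k-1}$ in $H^{s-l_k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{matrices}]
Choose $s_0>l_k+k+\dim X$, and take $q$ and $\eta$ from Proposition~\ref{LY}. Let $h_t:=M_t^{-1}1$. Integrating the equation $M_th_t=1$, we find $\int h_t\,dx=1$, and then $\cL_th_t=h_t$. So $h_t\,dx$ is the stationary probability measure.

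By Lemma~\ref{loss}, $t\mapsto h_t$ is $C^k$ with values in $H^{s_0-l_k}$, which embeds in $C^k(X)$. Hence $h$ is $C^k$ on $I\times X$.

Finally, the function $(t,x)\mapsto\log\|(\Lambda^iA(t,v,w))\,x_i\|$ is smooth, and each of its derivatives is bounded on $I\times X$ by a polynomial in $|v|+|w|$. Its expectation is therefore smooth. Formula \eqref{furstenberg} shows that the Lyapunov exponents are $C^k$ on $I$.
\end{proof}

\subsection{The density of states}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{stable}]
By Proposition~\ref{strip}, Theorem~\ref{matrices} applies to \eqref{transfer}, with $t=E$. This gives the statement on the Lyapunov exponents. To reach $N$, we use the Thouless formula for the strip (\cite{CS}; see also \cite{CL}):
$$
\Gamma(E):=\frac{\gamma_1(E)+\dots+\gamma_W(E)}{W}=\int\log|E-E'|\,dN(E').
$$
We claim that, if $\Gamma$ is $C^{k+1}$ on a bounded open interval $U$, then $N$ is $C^k$ on $U$.

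Let $\lambda$ be the restriction of $dN$ to a bounded neighbourhood of $\overline U$. The potential of $dN-\lambda$ is smooth on $U$. Hence the Hilbert transform of $\lambda$, which is a constant multiple of the derivative of its potential, is an element $u$ of $H^{-1}(\RR)$ of class $C^k$ on $U$. Up to sign, $\lambda$ is the Hilbert transform of $u$.

Let $\chi\in C_c^\infty(U)$ be equal to $1$ on an open interval $U'$. The Hilbert transform of $\chi u$ belongs to $H^k(\RR)$, and that of $(1-\chi)u$ is smooth on $U'$. Thus $N\in H^{k+1}_{\mathrm{loc}}(U')\subset C^k(U')$, which proves the claim.

Theorem~\ref{main} follows, as $k$ and $U$ are arbitrary. In Theorem~\ref{stable}, the measure $dN$ is supported in $[-M-4,M+4]$. We apply Theorem~\ref{matrices} with $k+1$ in place of $k$, with $I=[-M-5,M+5]$ and with $B=(1+2M)^q$.
\end{proof}

\section{Link with the Fourier transform of $\mu$}

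Let $W=1$. Then $X$ is the projective line, and the stationary measure is invariant under the random map
$$
x\longmapsto E-v-\frac1x .
$$
One step consists of a change of variable followed by a convolution, which multiplies the amplitude at frequency $\xi$ by $|\widehat\mu(\xi)|$. When $\widehat\mu$ tends to $0$, a single step already damps all high frequencies. This is the mechanism behind the earlier results.

For the Cantor measure it is absent, since for every $n\ge0$
$$
|\widehat\mu(2\pi3^n)|=c:=\prod_{i\ge1}\bigl|\cos(2\pi3^{-i})\bigr|>0 .
$$
Repeating the convolution is not enough either. Consider the affine recursion $x\mapsto v+x/3$, with the same noise. Its stationary law $\nu$ has compact support and satisfies $\widehat\nu(\xi)=\prod_{i\ge0}\widehat\mu(3^{-i}\xi)$. Therefore
$$
|\widehat\nu(2\pi3^n)|=c^n\,|\widehat\nu(2\pi)|,\qquad\text{with }\widehat\nu(2\pi)\ne0 .
$$
This decay is only polynomial in the frequency, and $\nu$ has no $C^\infty$ density.

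By Theorem~\ref{matrices}, replacing $x/3$ with $-1/x$ produces a $C^\infty$ density. The smoothness is thus due to the group generated by the steps, and not only to the law of the noise.

\section{Further developments and open questions}
\label{open}

\subsection{Atomless laws of dimension zero}
Is $N$ of class $C^\infty$ for every compactly supported law without atoms? Our method does not answer this question. Such a law can look finitely supported over arbitrarily long ranges of scales, and Proposition~\ref{spread} then fails. It would be enough to prove that $\|\theta(m')\Pi_R\|$ tends to $0$, without any rate, uniformly in $t\in I$ and in the measures $m'$ dominated by the law of a block. Section~\ref{stationary} uses nothing more.

\subsection{Large zero-dimensional parts}
Theorem~\ref{stable} requires the total mass of the zero-dimensional part to be small. Is it enough that each atom be small? A positive answer would include the uniform laws on large finite subsets of $[-1,1]$, with no arithmetic condition.

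\subsection{Wide strips}
The bounds on the derivatives of $N$ given by our proof depend on $W$, through the length of the blocks and the constants of the flattening lemma. Suppose that all the potentials are i.i.d.\ with the Cantor law. Are there bounds which do not depend on $W$? They would imply the smoothness of the density of states on $\ZZ^2$.

\begin{thebibliography}{99}

\bibitem{BQ}
Y.~Benoist and J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BQ2}
Y.~Benoist and J.-F.~Quint, \emph{On the regularity of stationary measures}, Israel J. Math. \textbf{226} (2018).

\bibitem{BdS}
Y.~Benoist and N.~de Saxc\'e, \emph{A spectral gap theorem in simple Lie groups}, Invent. Math. \textbf{205} (2016).

\bibitem{Bourgain12}
J.~Bourgain, \emph{Finitely supported measures on $SL_2(\RR)$ which are absolutely continuous at infinity}, Geometric aspects of functional analysis, Lecture Notes in Math., vol.~2050, Springer, 2012.

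\bibitem{Bourgain14}
J.~Bourgain, \emph{An application of group expansion to the Anderson--Bernoulli model}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem{BG}
J.~Bourgain and A.~Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $SU(2)$}, Invent. Math. \textbf{171} (2008).

\bibitem{BY}
J.~Bourgain and A.~Yehudayoff, \emph{Expansion in $SL_2(\RR)$ and monotone expanders}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem{BIS}
R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy, \emph{Local spectral gap in simple Lie groups and applications}, Invent. Math. \textbf{208} (2017); arXiv:1503.06473.

\bibitem{CK}
M.~Campanino and A.~Klein, \emph{A supersymmetric transfer matrix and differentiability of the density of states in the one-dimensional Anderson model}, Comm. Math. Phys. \textbf{104} (1986), 227--241.

\bibitem{CKM}
R.~Carmona, A.~Klein and F.~Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. \textbf{108} (1987).

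\bibitem{CL}
R.~Carmona and J.~Lacroix, \emph{Spectral theory of random Schr\"odinger operators}, Birkh\"auser, 1990.

\bibitem{CS}
W.~Craig and B.~Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. \textbf{90} (1983).

\bibitem{Glaffig}
C.~H.~Glaffig, \emph{Smoothness of the integrated density of states for random Schr\"odinger operators on multidimensional strips}, Ph.D. thesis, California Institute of Technology, 1988.

\bibitem{GM}
I.~Ya.~Goldsheid and G.~A.~Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math. Surveys \textbf{44} (1989).

\bibitem{GL}
S.~Gou\"ezel and C.~Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems \textbf{26} (2006).

\bibitem{GR}
Y.~Guivarc'h and A.~Raugi, \emph{Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence}, Z. Wahrsch. Verw. Gebiete \textbf{69} (1985).

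\bibitem{KLS}
A.~Klein, J.~Lacroix and A.~Speis, \emph{Regularity of the density of states in the Anderson model on a strip for potentials with singular continuous distributions}, J. Statist. Phys. \textbf{57} (1989).

\bibitem{KS}
A.~Klein and A.~Speis, \emph{Regularity of the invariant measure and of the density of states in the one-dimensional Anderson model}, J. Funct. Anal. \textbf{88} (1990).

\bibitem{Kogler}
C.~Kogler, \emph{Local limit theorem for random walks on symmetric spaces}, arXiv:2211.11128.

\bibitem{LePage}
\'E.~Le Page, \emph{R\'epartition d'\'etat d'un op\'erateur de Schr\"odinger al\'eatoire}, Probability measures on groups VII, Lecture Notes in Math., vol.~1064, Springer, 1984.

\bibitem{Lequen}
F.~Lequen, \emph{Absolutely continuous Furstenberg measures for finitely-supported random walks}, arXiv:2205.11138.

\bibitem{dS}
N.~de Saxc\'e, \emph{A product theorem in simple Lie groups}, Geom. Funct. Anal. \textbf{25} (2015).

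\bibitem{dS2}
N.~de Saxc\'e, \emph{Borelian subgroups of simple Lie groups}, Duke Math. J. \textbf{166} (2017).

\bibitem{ST}
B.~Simon and M.~Taylor, \emph{Harmonic analysis on $SL(2,\RR)$ and smoothness of the density of states in the one-dimensional Anderson model}, Comm. Math. Phys. \textbf{101} (1985).

\end{thebibliography}

\end{document}
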